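\documentclass[reqno,10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tI}{\mathrm{I}}
\newcommand{\tII}{\mathrm{II}}
\newcommand{\tIII}{\mathrm{III}}
\newcommand{\tIV}{\mathrm{IV}}

\begin{document}

\title[Hodge numbers of elliptic Calabi--Yau threefolds]{Bounding the sum of the Hodge numbers of elliptic Calabi--Yau threefolds}
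\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $h^{1,1}+h^{2,1}\leqslant 502$ for every smooth complex Calabi--Yau threefold which has an elliptic fibration with a rational section. This bound is optimal. Nothing is assumed about the base, the singular fibres or the Mordell--Weil group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The ground field is $\C$, and our terminology for singularities is that of \cite{KM}. The objects of this article are the following.

\begin{definition}
A \emph{Calabi--Yau threefold} is a smooth projective threefold $X$ with $K_X\sim 0$ and $H^1(X,\mathcal O_X)=0$. Its \emph{height} is
$$
h(X)=h^{1,1}(X)+h^{2,1}(X).
$$
We call $X$ \emph{elliptic} if it has a morphism onto a normal projective surface whose generic fibre is a curve of genus one with a rational point.
\end{definition}

Our result is the following theorem.

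\begin{thm}\label{main}
Let $X$ be an elliptic Calabi--Yau threefold. Then
$$
h^{1,1}(X)+h^{2,1}(X)\leqslant 502.
$$
Equivalently, the sum of the Betti numbers of $X$ is at most $1008$.
\end{thm}

\begin{remark}
Equality holds for known elliptic threefolds with Hodge numbers $(11,491)$, $(251,251)$ and $(491,11)$; see Section \ref{examples}.
\end{remark}

The number $502$ is the largest height in the Kreuzer--Skarke classification of toric hypersurfaces \cite{KS}. This led to the following expectation, which is stated for instance by Johnson and Taylor \cite{JT}.

\begin{conj}\label{conj}
Every Calabi--Yau threefold has height at most $502$.
\end{conj}

In the elliptic case, Gross \cite{Gro} proved birational boundedness, and Filipazzi, Hacon and Svaldi \cite{FHS} proved boundedness. These results give no explicit constant. Taylor \cite{T} derived $h^{2,1}\leqslant491$ from the minimal model program for the base and the anomaly formula of F-theory, and \cite{JT} enumerates the elliptic threefolds with $h^{2,1}\geqslant350$ by related methods. Kim, Vafa and Xu \cite{KVX} gave physical arguments for $h^{1,1}\leqslant491$. Two of the contributions to $h^{1,1}$ have been bounded explicitly by geometric methods: the Picard number of the base by Birkar and Lee (see the survey \cite{L}), and the Mordell--Weil rank by Grassi, Miranda, Paranjape, Srinivas and Weigand \cite{GMPSW}.

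Theorem \ref{main} settles Conjecture \ref{conj} for elliptic threefolds. Separate bounds on the two Hodge numbers cannot give anything better than $982$, so one has to show that divisors on $X$ are paid for by a loss of moduli.

We contract the base to a Hirzebruch surface. Its ruling makes $X$ birational to a pencil of elliptic K3 surfaces. In Sections \ref{compact} and \ref{cuspidal} we bound the number of divisors in each fibre of the pencil by a few local invariants. In Section \ref{intersection} we bound the sums of these invariants by intersection theory on ruled surfaces. The same invariants impose vanishing conditions on deformations of the Weierstrass equation, and we compare the two effects in Sections \ref{two}--\ref{none}.

\section{Preliminaries}

\subsection{Weierstrass equations}
Let $\Omega$ be a nonzero holomorphic $3$-form on $X$. Every divisorial valuation $w$ of $\C(X)$ has $\ord_w\Omega\geqslant0$, with equality exactly when $w$ is a prime divisor on $X$. By a \emph{divisor} we will mean a divisorial valuation with $\ord_w\Omega=0$. This also makes sense for finite extensions of $\C(X)$.

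Suppose that $\C(X)$ is the function field of the curve $y^2=x^3+fx+g$ over the function field of a surface $B$. Write $\Omega=(dx/y)\wedge\omega_B$. Then $f\omega_B^{-4}$ and $g\omega_B^{-6}$ are rational sections of $-4K_B$ and $-6K_B$ which do not depend on the equation. We denote them by $f$ and $g$ again, and put $\Delta=4f^3+27g^2$. For a prime divisor $v$ on a smooth model of $B$, let
$$
a(v)=\min\{\tfrac14\ord_vf,\ \tfrac16\ord_vg\}.
$$

\begin{lem}\label{kodaira}
We have $a(v)<1$. If $a(v)\geqslant0$, the divisors over $v$ are the irreducible components of the Kodaira fibre over $v$. If $a(v)<0$, there are none.
\end{lem}

\begin{proof}
Let $\pi$ be a uniformizer of $v$. Then $\pi^{\lfloor a(v)\rfloor}\Omega$ generates the canonical sheaf of the minimal regular model over $\mathcal O_v$. Every other divisorial valuation over $v$ has positive discrepancy over this model.
\end{proof}

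Components are counted over the residue field of $v$. We will use the following cases of Tate's algorithm \cite[IV.9]{S}. Fibres $\tIV$ and $\tIV^*$ have $2$ and $5$ components unless $g$ is a square in the completion. A fibre $\tI_0^*$ has $3$ components if its residual cubic is irreducible. A fibre $\tI_n$ has $\lfloor n/2\rfloor+1$ components unless $g/f$ is a square in the completion.

\subsection{Counting moduli}
We will bound $h^{2,1}$ by a transcendence degree.

\begin{lem}\label{general}
If $h(X)>42$, then $X$ has an elliptic deformation $X'$ such that every algebraically closed subfield of $\C$ over which $\C(X')$ is defined has transcendence degree at least $h^{2,1}(X)$ over $\Q$.
\end{lem}

\begin{proof}
By \cite[Section 5]{Ko}, the fibration extends to all small deformations of $X$, unless a finite \'etale cover of $X$ is the product of an elliptic curve with a K3 or abelian surface. In the latter case $h(X)\leqslant42$. Since $H^2(X,\mathcal O_X)=0$, the class of a rational section extends. It has degree one on the fibres, so small deformations are elliptic.

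Deformations of $X$ are unobstructed. Hence a Hilbert scheme gives a family containing $X$, over a smooth $\overline\Q$-variety $M$, with surjective Kodaira--Spencer map. Let $X'$ be the fibre over a $\overline\Q$-generic point $o$ near $[X]$. Suppose that $\C(X')$ is defined over $k$, and let $M'$ be the closure of $o$ over $k$. Its codimension is at most the transcendence degree of $k$. Very general points of $M'$ are $\Aut(\C/k)$-conjugate to $o$, so their fibres are birational to $X'$. The $\Q$-span of the periods of $\Omega$ is a birational invariant up to a scalar. Thus the local period map $[\Omega]$ takes countably many values at these points, and is locally constant on $M'$. It has rank $h^{2,1}$ everywhere on $M$, so $M'$ has codimension at least $h^{2,1}$.
\end{proof}

From now on we replace $X$ by $X'$. Suppose that $B$ is $\PP^2$ or $\F_n$. The group $G=\Aut^0(B)\times\mathbb G_m$ acts on the pairs $(f,g)$, the second factor by rescaling $\Omega$. The stabilizer of our pair is finite, since otherwise $X$ would be uniruled. The smallest algebraically closed field of definition of the orbit is also a field of definition of $\C(X)$. So after moving $(f,g)$ to a very general point of its orbit, its coefficients generate a field of transcendence degree at least $h^{2,1}+\dim G$. We always make this move.

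Derivations of $\C$ act on $(f,g)$ through the coefficients. Given $\pi$ complex numbers, called \emph{parameters}, let $T$ be the $\C$-vector space of all $(\partial f,\partial g)$, where $\partial$ runs over the derivations killing the parameters. Then
\begin{equation}\label{moduli}
h^{2,1}(X)+\dim G\leqslant \pi+\dim T.
\end{equation}

\subsection{Pencils of K3 surfaces}
Put $K=\C(t)$. A divisor $w$ lies over $s\in\PP^1$ with \emph{multiplicity} $k>0$ if a local parameter at $s$ has order $k$ along $w$. The reduction of the base in the next proof is standard; see \cite{Gra, Gro}.

\begin{lem}\label{pencil}
Suppose that $h(X)>302$. Then $\C(X)$ is the function field of an elliptic K3 surface
$$
Y:\ y^2=x^3+f(z)x+g(z),\qquad f,g\in K[z],\quad \deg f\leqslant8,\quad \deg g\leqslant12,
$$
with $\Omega=dx\wedge dz\wedge dt/y$, such that

(1) there is a divisor of multiplicity one over every $s\in\PP^1$;

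(2) either $Y$ has a fibre $\tII^*$, or it has no fibre $\tI_n^*$ with $n\geqslant7$.
\end{lem}

Here and below, the fibres of $Y$ are its geometric fibres over the $z$-line.

\begin{proof}
There is a divisor over every curve of the given base, so $f$ and $g$ are regular there by Lemma \ref{kodaira}. By the negativity lemma they are regular on the minimal resolution, and hence on a minimal surface $B$. We have $q(B)=p_g(B)=0$, and $-12K_B$ is effective. So $B$ is an Enriques surface, $\PP^2$ or $\F_n$.

In the first case $f$ and $g$ become constant on the K3 cover. Then $X$ is birational to a free quotient of the product of this cover with an elliptic curve, and $h(X)\leqslant42$ by \cite{B}.

Let $B=\PP^2$. If $f$ and $g$ have multiplicities at least $4$ and $6$ at some point, we pass to $\F_1$. Otherwise $a(v)<0$ for every exceptional $v$, because a boundary of multiplicity less than one on a smooth surface is terminal. Then $h^{1,1}(X)$ is the sum of $2$, the Mordell--Weil rank, and the numbers of non-identity fibre components over plane curves. By the Shioda--Tate formula, this is at most the Picard number of the elliptic surface over a very general line. That surface has $\chi(\mathcal O)=3$, so $h^{1,1}(X)\leqslant30$. Also $h^{2,1}(X)\leqslant91+190-9=272$ by (\ref{moduli}).

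So we may take $B=\F_n$, with coordinate $t$ on the base of the ruling. By Lemma \ref{kodaira}, the equation of $Y$ is minimal and (1) holds.

Suppose that $Y$ has a fibre $\tI_n^*$ with $n\geqslant7$. It is the only such fibre, so it is defined over $K$. Let $O$ be the zero section and $\Theta_0$ the component meeting $O$. Let $C_0,C_1,\dots$ be the chain of double components starting next to $\Theta_0$, and $\Theta_1$ the other simple component meeting $C_0$. These curves are defined over $K$, and
$$
2O+4\Theta_0+3\Theta_1+6C_0+5C_1+4C_2+3C_3+2C_4+C_5
$$
is a fibre $\tII^*$ of another elliptic fibration on $Y$, with section $C_6$. We use that fibration instead. This does not affect (1).
\end{proof}

We fix such a $Y$. Let $\rho$ be its Picard number over $K$, and let $m_s$ be the number of divisors over $s$. The remaining divisors are the prime divisors of $Y$, so
\begin{equation}\label{picard}
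h^{1,1}(X)=1+\rho+\sum_s(m_s-1).
\end{equation}
Let $p_i\in\PP^1(\overline K)$ be the zeros of $\Delta$, with multiplicities $e_i$. Thus $\sum e_i=24$. The number $a(p_i)$ is $0$ for a fibre $\tI_n$. It is $\frac23,\frac34,\frac56$ for $\tIV^*,\tIII^*,\tII^*$, and we call these three types \emph{large}. It is at most $\frac12$ for all other types.

By the Torelli theorem, the complex Weierstrass equations of K3 surfaces with Picard number at least $\rho$ lie in countably many varieties of dimension at most $(20-\rho)+4$. This set of equations is invariant under $\Aut(\C)$. Hence the $22$ coefficients of $f$ and $g$ in $K$ generate a field of transcendence degree at most $24-\rho$ over $\Q$. It follows that
\begin{equation}\label{rank}
\dim_K(K\cdot T)\leqslant24-\rho.
\end{equation}
If one or two fibres $\tII^*$ are placed at $z=\infty$ or at $z=0,\infty$, there are fewer coordinate changes, and the same argument gives $23-\rho$ or $22-\rho$.

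\subsection{The tree of discs}
Fix $s$, and let $t$ now denote a local parameter at $s$. Let $\mathbb K$ be the field of Puiseux series, with valuation $\nu$. Put $K_k=\C((t^{1/k}))$, $\Gamma_k=\operatorname{Gal}(\mathbb K/K_k)$ and $\Gamma=\Gamma_1$.

The discs $P=D(\zeta,u)=\{\nu(z-\zeta)\geqslant u\}$ with $u\in\Q$ are the rational points of a tree with metric $|du|$. The directions at $P$ form a projective line, and we identify a direction with the part of the tree to which it leads. Each divisor over $s$ restricts on $K(z)$ to a multiple of the Gauss valuation $\nu_P$ of some $P$, unique up to $\Gamma$. We say that it lies over $P$.

We call $P$ \emph{$k$-integral} if it has a centre in $K_k$ and $ku\in\Z$, and \emph{integral} if it is $1$-integral. A $\Gamma_k$-fixed point has a centre in $K_k$, by averaging. If it is not $k$-integral, then $\Gamma_k$ fixes exactly two of its directions, the \emph{poles}. Each pole contains a $k$-integral point at distance less than $1/k$, and all other $k$-integral points lie beyond these two. The \emph{denominator} of a $\Gamma$-fixed point is that of $u$. It is the order of the rotation by which $\Gamma$ acts on the directions.

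Put
$$
\lambda(P)=\min\{\tfrac14\nu_Pf,\tfrac16\nu_Pg\},\qquad
\varphi(P)=1+u-\lambda(P),\qquad
\psi(P)=\nu_P\Delta-12\lambda(P)\geqslant0.
$$
The functions $\varphi$ and $\psi$ do not depend on the coordinate $z$. The first is a weight function in the sense of \cite{MN}.

If $P$ is $k$-integral, we call $k\varphi(P)$ its \emph{level}. After adjoining $t^{1/k}$, the form $dz\wedge dt$ has order $k(1+u)-1$ along the valuation $k\nu_P$, so the level equals $1-a(k\nu_P)$. In particular $\varphi>0$. A divisor of multiplicity $k$ is unramified in this extension, and its multiplicity becomes one. By Lemma \ref{kodaira}, \emph{the divisors of multiplicity $k$ inject into the set of simple fibre components over the $k$-integral points of level at most $1$.} The possible levels and the maximal numbers of simple components are
\begin{equation}\label{levels}
\begin{array}{c|cccccccc}
\text{level}&\frac16&\frac14&\frac13&\frac12&\frac23&\frac34&\frac56&1\\[2pt]\hline
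\text{fibre}&\tII^*&\tIII^*&\tIV^*&\tI^*_{k\psi}&\tIV&\tIII&\tII&\tI_{k\psi}\\
\text{number}&1&2&3&4&3&2&1&\max\{1,k\psi\}.
\end{array}
\end{equation}

Let $\bar f,\bar g$ be the reductions of $t^{-4\lambda}f,t^{-6\lambda}g$ at $P$. They are binary forms of degrees $8$ and $12$, not both zero. The \emph{mass} of a direction $U$ is
$$
\mu(U)=\min\{\tfrac14\ord_U\bar f,\tfrac16\ord_U\bar g\}.
$$
The masses at $P$ add up to at most $2$, and $\mu(U)\geqslant\sum_{p_i\in U}a(p_i)$. Put $e(U)=\sum_{p_i\in U}e_i$. The slopes of $\varphi$ and $\psi$ in the direction $U$ are
\begin{equation}\label{slopes}
\varphi'=1-\mu(U),\qquad \psi'=e(U)-12\mu(U).
\end{equation}
If $\psi(P)>0$, then $(\bar f,\bar g)=(-3\chi^2,2\chi^3)$ for a binary quartic $\chi$, and $\mu(U)=\frac12\ord_U\chi$.

Any two slopes of $\varphi$ at a point have nonnegative sum, so $\varphi$ is convex. It grows towards all ends of the tree, since $a(p_i)<1$. Hence its minimum $\ell$ is attained on a $\Gamma$-invariant segment $I$, possibly a point. By Lemma \ref{pencil}(1), some integral point has $\varphi\leqslant1$. So $0<\ell\leqslant1$.

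Directions along $I$ have mass $1$, so the other directions at an interior point of $I$ have mass $0$. A direction $U$ leaving $I$ has mass at most $\frac56$. At each point of $U$, the outgoing directions have total mass at most $\mu(U)$. The segment $I$ corresponds to the chain of components in the degenerations of elliptic K3 surfaces studied in \cite{ABE, LW, OO}.

Let $L$ be the length of $I$, and let $\psi_0,\psi_1$ be the values of $\psi$ at its ends. Put
$$
c=1-\ell,\qquad \Psi=\max_I\psi,\qquad \Lambda=6L+\tfrac12(\psi_0+\psi_1).
$$

\begin{definition}
The point $s$ is \emph{compact} if $L=\Psi=0$, and \emph{cuspidal} otherwise. The segment $I$ is \emph{folded} if $L>0$ and $\Gamma$ exchanges its ends.
\end{definition}

By (\ref{slopes}), $\psi$ is concave on $I$, with slopes between $-12$ and $12$. Let $\bar p_i$ be the retraction of $p_i$ to $I$. For every $P\in I$,
\begin{equation}\label{Lambda}
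\Lambda=\psi(P)+\tfrac12\sum_ie_i\dist(P,\bar p_i).
\end{equation}
Indeed the right hand side has slope zero, and its average over the two ends is $\Lambda$. In particular $\Lambda\geqslant\Psi$.

\begin{lem}\label{large}
Suppose that $s$ is cuspidal and $Y$ has a large fibre. Then $L>0$, and the large fibres retract to distinct ends of $I$. At such an end $\psi$ vanishes, and its slope along $I$ is at most $3,2,1$ for $\tIV^*,\tIII^*,\tII^*$ respectively.
\end{lem}

\begin{proof}
The direction at $\bar p_i$ containing $p_i$ has mass in $[\frac23,1)$. So $\psi(\bar p_i)=0$, the point $\bar p_i$ is an end, $L>0$, and no second large fibre retracts to it. The reduction at $\bar p_i$ defines a rational elliptic surface. Its fibre in the direction of $I$ is $\tI_\sigma$, where $\sigma$ is the slope of $\psi$. Its fibre in the direction of $p_i$ has root lattice of rank at least $6,7,8$ respectively. The total rank is at most $8$, which gives the bounds.
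\end{proof}

For each end of $I$, let $\sigma_0$ or $\sigma_1$ be $3$, $2$ or $1$ in the situation of the lemma, and $12$ otherwise. The number $\theta=1/2\sigma_0+1/2\sigma_1$ depends only on $Y$. Identify $I$ with $[0,L]$. Then $\psi$ is bounded by the positive part of
$$
\min\{\Psi,\ \psi_0+\sigma_0u,\ \psi_1+\sigma_1(L-u)\}.
$$
Over the real line, the graph of this function bounds a trapezoid with base $\Lambda/6$ and area
\begin{equation}\label{area}
A=\Psi\Lambda/6-\theta\Psi^2.
\end{equation}
A concave corner where the slope drops by $\sigma$ causes an error of at most $\sigma/8k$ in the midpoint rule with step $1/k$. So for every progression of step $1/k$ in $I$,
\begin{equation}\label{sum}
\sum\psi(P)\leqslant kA+3/k.
\end{equation}

\section{Counting divisors I: compact points}\label{compact}

In this section and the next we fix $s$ and write $m=m_s$.

Let $P$ be a $\Gamma$-fixed end of $I$ with $\psi(P)=0$. This includes the case where $s$ is compact and $I=\{P\}$. Let $m(P)$ be the number of divisors lying over the directions at $P$ which leave $I$. We compare it with the corresponding number for an isotrivial family.

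Choose $z$ so that $P=D(0,u)$ and, if $L>0$, so that the direction along $I$ is $\infty$. Let $n$ be the denominator of $u$, let $r\in\{1,2,3,4,6\}$ be the denominator of $n\ell$, and put $N=nr$. With $\lambda=\lambda(P)$, the substitution
$$
t=\tau^N,\qquad z=t^u\bar z,\qquad x=t^{2\lambda}\bar x,\qquad y=t^{3\lambda}\bar y
$$
gives an equation $\bar y^2=\bar x^3+f^\sharp(\tau,\bar z)\bar x+g^\sharp(\tau,\bar z)$ which is regular at $\tau=0$. Up to a constant,
$$
\Omega=\tau^{N\ell}\omega\wedge\frac{d\tau}\tau,\qquad \omega=\frac{d\bar x\wedge d\bar z}{\bar y}.
$$
Let $\bar z$ range over $\PP^1$ if $L=0$, and over $\mathbb A^1$ if $L>0$. The fibre $\tau=0$ has Du Val singularities. Its minimal resolution $Y_0$ is a K3 surface in the first case, and a rational elliptic surface minus a smooth or multiplicative fibre in the second. The deck transformation $\gamma:\tau\mapsto e^{2\pi i/N}\tau$ acts on $Y_0$ with order $N$, and on the $\bar z$-line with order $n$.

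For $0<k<N$, let $b_k$ be the number of $\gamma$-orbits of isolated fixed points of $\gamma^k$, plus twice the number of orbits of fixed curves contained in fibres. Let $J$ be the number of positive integers $k$ with $k\ell<1$.

\begin{lem}\label{isotrivial}
We have $m(P)\leqslant\sum_{k=1}^Jb_k$ and $m(P)\leqslant\frac12\sum_{k=1}^{N-1}b_k$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We specialize the divisors to $(Y_0\times\mathbb A^1)/\langle\gamma\rangle$.

Replace $\tau$ by $\sigma\tau$ in $f^\sharp$ and $g^\sharp$, where $\sigma$ is a new variable fixed by $\gamma$. Let $\mathcal W$ be the quotient of the resulting Weierstrass fourfold by $\gamma$, and put $D=\{\tau=0\}$ and $W_0=\{\sigma=0\}$. The quotient map is \'etale in codimension one. By inversion of adjunction (\cite[Theorem 5.50]{KM}, \cite{Ka}), after shrinking $\mathcal W$ around $D$ the pair $(\mathcal W,D)$ is plt and $(\mathcal W,D+W_0)$ is lc. The form
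$$
\Theta=\tau^{N\ell}\omega\wedge\frac{d\tau}\tau\wedge\frac{d\sigma}\sigma
$$
has divisor $(N\ell-1)D-W_0$. The function field of $\mathcal W$ is $\C(X)(\sigma)$, and $\Theta$ equals $\Omega\wedge d\sigma$ up to a constant and a power of $\sigma$.

So the divisors counted by $m(P)$, of multiplicities $k_i$, give exceptional divisors $E_i$ over $\mathcal W$ which dominate the $\sigma$-line. They satisfy $\ord_{E_i}\Theta=0$, and their log discrepancies for $(\mathcal W,D+W_0)$ are $1-k_i\ell<1$. Apply \cite[Corollary 1.4.3]{BCHM} to $(\mathcal W,(1-\epsilon)D)$. We get a projective birational morphism from a $\Q$-factorial variety $\mathcal W'$ which extracts exactly the $E_i$. The pair $(\mathcal W',D'+W_0'+\sum k_i\ell E_i)$ is lc, where primes denote strict transforms.

The restrictions of the $E_i$ to the normalization of $W_0'$ are linearly independent. Indeed, a nonzero combination of the $E_i$ has nonzero degree on a family of contracted curves covering one of them \cite[Lemma 3.6.2]{BCHM}, and these curves specialize into $W_0'$. So the restrictions have at least $m(P)$ prime components in total.

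No component of $E_i\cap W_0'$ lies in $D'$, since an lc surface germ with two reduced boundary branches has no further boundary \cite[Theorem 4.15]{KM}. By adjunction, the residue $\Omega_0=\tau^{N\ell}\omega\wedge d\tau/\tau$ has order at most $0$ along these components. We have found at least $m(P)$ divisorial valuations $w$ of $(Y_0\times\mathbb A^1)/\langle\gamma\rangle$ with $\ord_w\Omega_0\leqslant0$, each centred in a fibre of $Y_0\times\{0\}$.

\textbf{Step 2.} We count these valuations by ages, as in \cite{IR}.

Extend $w$ to $Y_0\times\mathbb A^1$ without rescaling, and put $k=Nw(\tau)$. Its log discrepancy for $(Y_0\times\mathbb A^1,Y_0\times\{0\})$ is positive and at most $1-k\ell$. Its inertia group is generated by $\gamma^k$, so its centre lies in a component $Z$ of the fixed locus of $\gamma^k$. Choose normal coordinates to $Z$ in $Y_0$ with eigenvalues $e^{2\pi i\alpha_j}$, $0<\alpha_j<1$. Their values under $w$ are congruent to $\alpha_j$ modulo $\Z$. So the age $\sum\alpha_j$ is at most the log discrepancy. The age is congruent to $-k\ell$, because $\Omega_0$ is invariant. Hence it equals $1-k\ell$, and $w$ is the monomial valuation along $Z\times\{0\}$ with weights $\alpha_j$ and $k/N$. In particular $Z$ lies in a fibre, and $w$ is determined by $k$ and the orbit of $Z$. This proves the first inequality.

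We have $b_k=b_{N-k}$. If $N\ell\geqslant2$, then $J<N/2$, and the second inequality follows from the first. If $N\ell=1$, it follows because the ages of $\gamma^k$ and $\gamma^{N-k}$ at an isolated fixed point add up to $2$, so at most one of them is less than $1$.
\end{proof}

\begin{lem}\label{lefschetz}
Let $F$ be a fibre of $Y_0$, with Euler number $e$.

(1) If $n\nmid k$, only the fibres over the poles contribute to $b_k$. The contribution of $F$ is at most $e$ if $F$ is additive, and at most $\max\{e,4\}$ in general.

(2) If $n\mid k$, only additive fibres contribute. The contribution of $F$ is at most $e-1$, and at most $e-2$ if $\gamma^k$ has order $2$ or $3$.

(3) If $n>1$, there is an orbit of $n$ singular fibres outside the poles. If $r\geqslant3$, all singular fibres are additive and have $2\leqslant e\leqslant10$. If $r=4$ then $3\mid e$, and if $r=3$ or $6$ then $2\mid e$.
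\end{lem}

\begin{proof}
The fixed locus in $Y_0$ is smooth, and its intersection with $F$ has Euler number equal to the Lefschetz number of $\gamma^k$ on $F$. The latter is at most $e$ for an additive fibre. For a cycle of curves it is at most $e$ or at most $4$, according as the orientation is preserved or not. A smooth fibre is either fixed or has at most four fixed points. This proves (1).

In (2), $\gamma^k$ is a nontrivial automorphism of the generic fibre. Smooth fibres contribute nothing. If there is a multiplicative fibre, then $\gamma^k=-1$, which fixes none of its components and has no isolated fixed points. One point of $F$ lies on the zero section. If the order is $2$ or $3$, a second point lies on another horizontal fixed curve.

The first assertion of (3) follows from the Shioda--Tate formula: two fibres cannot account for the Euler number of a K3 surface, nor for that of a rational elliptic surface if one of them is smooth or multiplicative. If $r\geqslant3$, then $\bar f=0$ or $\bar g=0$, which gives the rest.
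\end{proof}

\begin{prop}\label{typeI}
Let $s$ be compact with $m\geqslant2$. Then $c\geqslant\frac1{18}$, and one of the following holds.

(1) $m+1\leqslant235c$.

(2) $\ell=\frac1{42}$, $m\leqslant241$, and $P$ is at distance $\frac17$ from an integral point.
\end{prop}

We call $s$ \emph{exceptional} in case (2).

\begin{proof}
If $c=0$, then $m=1$. There are at most $9$ divisors over $P$ itself, and at most $5$ if $r\leqslant2$. When $n>1$, let $E\leqslant24-n$ be the sum of the Euler numbers of the fibres over the poles. By Lemma \ref{lefschetz},
\begin{equation}\label{bk}
b_k\leqslant\max\{8,E+4\}\leqslant26\quad(n\nmid k),\qquad b_k\leqslant24\quad(n\mid k).
\end{equation}

\textbf{Case 1: $0<c<\frac16$.} All divisors lie over integral points with $\varphi=1$. The point $P$ is not integral, and each pole contains at most one such point. If both do, then $c\geqslant\frac1{12}$, since the slopes of $\varphi$ are at least $\frac16$. Where $\psi>0$, a direction leading away from $P$ has mass $0$ or $\frac12$, so $\psi'\leqslant36\varphi'$. Hence $\psi\leqslant36c$ at these points. Thus $m\geqslant2$ forces $c\geqslant\frac1{18}$, and $m+1\leqslant3+72c\leqslant235c$.

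\textbf{Case 2: $c\geqslant\frac16$ and $J\leqslant7$.} We have $m+1\leqslant10+26J$. This is less than $235/6$ for $J=1$, and less than $235(1-1/J)<235c$ for $2\leqslant J\leqslant7$.

\textbf{Case 3: $J\geqslant8$.} Now $n>1$ and $235c>205$, so $m\leqslant204$ is enough for (1). By Lemma \ref{isotrivial} and (\ref{bk}),
$$
m(P)\leqslant12(r-1)+\tfrac12r(n-1)\max\{8,E+4\}.
$$
If $r\leqslant2$, the last term is at most $184$, so $m\leqslant201$. If $r=3$ or $4$, then $E\leqslant24-(r-1)n$. The last term is then at most $132$, so $m\leqslant177$.

Let $r=6$. Then $E\leqslant24-2n$, and $N\ell$ is prime to $6$. If $N\ell\geqslant5$, then $J<6n/5$, and
$$
m\leqslant9+24+\tfrac65n\max\{8,28-2n\}<151.
$$
So assume that $\ell=1/6n$. If the fibres over both poles are singular, then
$$
m\leqslant9+3(n-1)E+\tfrac52\Big(E+\frac{24-E}n\Big)\leqslant14+(24-2n)(3n-\tfrac12).
$$
This is at most $198$ for $n\leqslant4$. For $n\geqslant5$ it is at most $224$, while $235c>227$.

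Finally suppose that the fibre over one pole is smooth. Since $\gamma^n$ acts on it with order $6$, so does $\gamma$, and $n$ is prime to $6$. For $n\nmid k$ and $k\equiv0,1,\dots,5\pmod6$, this fibre contributes $2,1,2,2,2,1$ to $b_k$. As $E\leqslant10$ and $2n\mid24-E$, the pair $(n,E)$ is $(5,4)$, $(11,2)$ or $(7,10)$. In the first two cases
$$
m\leqslant9+60+3(n-1)(E+2)\leqslant189.
$$
In the last case $\ell=\frac1{42}$, and the singular fibres are one $\tII^*$ and one orbit of type $\tII$. The $36$ values of $k$ prime to $7$ contribute at most $360+60$ to $\sum b_k$. By Lemma \ref{lefschetz}(2), the other five contribute at most $42+2$. Hence $m\leqslant9+232=241$. The smooth pole has mass $0$. If its first integral point is at distance $i/7$, then $\frac1{42}+\frac i7\in\frac1{12}\Z$, so $i=1$.
\end{proof}

\begin{lem}\label{ends}
If $L>0$, then $m(P)\leqslant10J$. If moreover $\ell=\frac16$, then $m(P)\leqslant26$, and $m(P)\leqslant22$ when $P$ is integral.
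\end{lem}

\begin{proof}
The Euler numbers of the fibres of $Y_0$ are at most $10$ and add up to at most $12$. So $b_k\leqslant10$ by Lemma \ref{lefschetz}.

Let $\ell=\frac16$, so that $J=5$. If $n\mid6$, then $N=6$ and $m(P)\leqslant25$. If $n=4$ or $5$, then $r\geqslant3$, the fibre over $\bar z=0$ has $e\leqslant4$, and $m(P)\leqslant4\cdot4+10$. If $n\geqslant7$, that fibre has $e\leqslant5$, and $m(P)\leqslant25$. If $n=1$, there are at least two singular fibres, and $m(P)\leqslant\frac12\sum_F(5e(F)-8)\leqslant22$.
\end{proof}

\section{Counting divisors II: cuspidal points}\label{cuspidal}

\begin{prop}\label{cusp}
Let $s$ be cuspidal, and assume $m\geqslant2$ if $\ell=1$. Then $\ell\in\frac14\Z\cup\frac16\Z$, and $L\Psi=0$ unless $\ell\in\{\frac12,1\}$. We have $m+2\leqslant\kappa+V$, where $\kappa$ and $V$ are given by
$$
\begin{array}{c|c|c}
\ell&\kappa&V\\\hline
1/6&87&30L+15\Psi\\
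1/4&71&20L+14\Psi\\
1/3&49&12L+8\Psi\\
1/2&34&2A+\Lambda+\frac73\Psi\\
2/3,\ 3/4,\ 5/6&25&3L+2\Psi\\
1&0&A+\Lambda+\Psi.
\end{array}
$$
If $\ell=\frac16$ and $L>0$, then $m\leqslant61+30L$. If in addition $I$ is folded or has integral ends, then $m\leqslant53+30L$.
\end{prop}

Note that $\kappa\leqslant235c$ in every row. We first treat the directions at a point where $\psi$ is positive.

\begin{lem}\label{tate}
Let $P\in I$ be $\Gamma$-fixed with $\psi(P)>0$, let $k\ell<1$, and let $U$ be a $\Gamma_k$-fixed direction at $P$ leaving $I$. Suppose that the first $k$-integral point of $U$ has level $\alpha\geqslant\frac13$. Then the number of divisors of multiplicity $k$ over $U$ is at most
$$
\beta+(1-\mu(U))\,k\psi(P)+e(U)(1-k\ell),
$$
where $\beta=5$ in general, $\beta=3$ if $\alpha>\frac12$, and $\beta=1$ if $\alpha\geqslant1$.
\end{lem}

The condition $\alpha\geqslant\frac13$ is automatic when $k\ell\geqslant\frac14$.

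\begin{proof}
We have $\mu(U)\leqslant\frac12$. A further $k$-integral point of level at most $1$ must lie in a direction of mass at least $\alpha$ at the first point. So there is at most one. It exists only if $\alpha\leqslant\frac12$, and its level is at least $\frac56$. By (\ref{levels}), it is enough to prove the bound with $\beta=1$ for the divisors over a point $Q$ of level $1$. We may assume $\psi(Q)>0$.

Let $(Q',Q]$ be the largest subinterval of $(P,Q]$ ending at $Q$ on which $\psi>0$. Either $Q'=P$ or $\psi(Q')=0$. On this interval the slope of $\varphi$ is nondecreasing, with values $\frac12$ or $1$. At a point where it jumps, the simple zero of $\chi$ gives a third $\Gamma_k$-fixed direction. That point would be $k$-integral, and $Q$ would have level greater than $1$. So the slope is constant, and it equals $1-\mu(U)$ if $Q'=P$.

If the slope is $1$, there are at most $k\psi(Q)\leqslant k\psi(Q')+e(U)(1-k\ell)$ divisors. If it is $\frac12$, the quartic $\chi$ at $Q$ has a triple zero, so $g/f$ is not a square. Then the number is at most $1+\frac12k\psi(Q)\leqslant1+\frac12k\psi(Q')+e(U)(1-k\ell)$.
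\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
We begin with an observation. If $\psi(P)>0$ and $\mu(U)=0$, then $f$ and $g$ have no zeros in $U$. Hence $3\nu_Qf=2\nu_Qg$ for $Q\in U$, and $\varphi\in\frac12\Z$ at the integral points of $U$.

Suppose first that $\ell=1$. Then $m\leqslant\sum\max\{1,\psi(P)\}$, summed over the integral points of $I$. If $L\geqslant1$, the sum of the $\psi(P)$ is at most $A+\Psi$ by concavity, so $m+2\leqslant A+\Psi+L+3\leqslant V$. If $L<1$, there is only one term, so $2\leqslant m\leqslant\Psi\leqslant\Lambda$, and again $m+2\leqslant V$. From now on $\ell<1$.

\textbf{Case 1: $L>0$ and $I$ is not folded.}

Choose $z$ so that the discs of $I$ have centre $0$. In the interior of $I$, the dominant terms of $f$ and $g$ are constant multiples of $t^{4c}z^4$ and $t^{6c}z^6$. At least one occurs, and both occur if $\Psi>0$. This gives the assertions on $\ell$. No divisor lies over a direction of mass $0$ at an interior point: such a direction contains $k$-integral points only if the interior point is $k$-integral, and then their levels exceed $1$.

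Suppose that $\ell\neq\frac12$, so that $\Psi=0$. There are at most $kL+1$ points of $I$ which are $k$-integral. By (\ref{levels}) and Lemma \ref{ends},
$$
m\leqslant20L+9+60,\qquad m\leqslant12L+7+40,\qquad m\leqslant3L+3+20
$$
for $\ell=\frac14$, $\ell=\frac13$ and $\ell>\frac12$ respectively.

For $\ell=\frac16$, the only dominant term is $t^5z^6$, whose exponent vector is primitive. Consider the curve corresponding to a point of $I$, and the point of this curve given by a direction along $I$. The leading coefficient of $g$ has odd order there if the denominator is $2$ or $4$. Its order is prime to $3$ if the denominator is $3$, and then the residual cubic is totally ramified there. So points of denominators $1,\dots,6$ carry at most $9,5,3,2,1,1$ divisors. Equivalently, each $k$-integral point counts with weight $1,2,2,2,1,1$ for $k=1,\dots,6$. This gives at most $30L+9$ divisors over $I$. By Lemma \ref{ends}, $m\leqslant30L+61$, and $m\leqslant30L+53$ if the ends are integral.

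Suppose that $\ell=\frac12$. An integral point of $I$ carries at most $\psi+5$ divisors. A point of denominator $2$ carries at most $\psi+1$, because the dominant term $tz^2$ of $g/f$ is not a square when $\psi>0$. By (\ref{sum}), there are at most $2A+6L+\frac{13}2$ divisors over $I$. An end with $\psi_i=0$ adds at most $10$. By Lemma \ref{tate}, an end with $\psi_i>0$ adds at most $3+\psi_i+\frac12\sum e(U)$, summed over the directions leaving $I$ at that end. Indeed only two directions of mass $\frac12$ count if the end is integral, and only one pole counts if it is not. Altogether
$$
m\leqslant2A+6L+\psi_0+\psi_1+\tfrac{13}2+25\leqslant2A+\Lambda+\Psi+32.
$$

\textbf{Case 2: $I$ is folded.}

The midpoint has denominator $2$, and its poles have mass $0$. At their first integral points $\varphi=\ell+\frac12$, which gives the assertions on $\ell$. Divisors of odd multiplicity lie over these poles. Divisors of even multiplicity can be counted after adjoining $t^{1/2}$, which unfolds $I$, and only one half of $I$ is needed.

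Suppose that $\ell\neq\frac12$. Then $\Psi=0$, and $e(U)=0$ for both poles. Each odd $k$ with $k\ell<1$ contributes at most $8$. The end contributes at most $10$ for each even $k$ with $k\ell<1$, by Lemma \ref{ends} over $K_2$. Half of $I$ has at most $kL/2+1$ points which are $k$-integral. Thus $m$ is at most
$$
12L+51,\qquad6L+31,\qquad3L+21,\qquad8
$$
for $\ell=\frac16$, $\frac14$, $\frac13$ and $\ell>\frac12$ respectively.

Suppose that $\ell=\frac12$. The two poles contribute at most $2+2\Psi+12$. The $2$-integral points of $I$ other than the midpoint are conjugate in pairs. So $I$ carries at most $\Psi+\sum(\psi+1)$ divisors, summed over all its $2$-integral points. By (\ref{sum}), $m\leqslant2A+2L+3\Psi+17$. This is enough, since $2L\leqslant\Lambda/3$ and $\Psi\leqslant\Lambda$.

\textbf{Case 3: $I=\{P\}$.}

Here $\Lambda=\Psi>0$, and $\chi$ has four simple zeros. The denominator $n$ of $P$ is at most $4$, and $n\ell\in\frac12\Z$. If $n=4$, the poles have mass $0$, so $\ell\in\frac14\Z$ by the observation. This gives the assertion on $\ell$.

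Suppose that $\ell\geqslant\frac14$, and let $k\ell<1$. If $P$ is $k$-integral, its level is $\frac12$, and only $P$ and the four directions of mass $\frac12$ count. Otherwise only the two poles count. In both cases Lemma \ref{tate} gives at most $10+2k\Psi+24(1-k\ell)$ divisors of multiplicity $k$. If $k\ell=1$, there are at most $1+k\Psi/2$, since $\chi$ is not a square. Thus $m$ is at most
$$
67+14\Psi,\qquad45+8\Psi,\qquad23+3\Psi,\qquad18+2\Psi
$$
for $\ell=\frac14$, $\frac13$, $\frac12$ and $\ell>\frac12$ respectively.

Suppose that $\ell=\frac16$. Then $n=3$. One pole $U_0$ has mass $0$, the other pole $U_1$ has mass $\frac12$, and the remaining zeros of $\chi$ form the orbit of a direction $U_2$. The point $P$ carries at most $3\Psi+5$ divisors.

By the observation, the first integral point of $U_0$ is at distance $\frac13$. The only points of $U_0$ carrying divisors are this one, with a fibre $\tI^*_\psi$, and the point at distance $\frac1{12}$, with a fibre $\tI_{4\psi}$. On $U_0$, the function $g/f$ is $t$ times a square. So these points carry at most $3\Psi+6+\frac12e(U_0)$ divisors.

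For $k=1,\dots,5$, the first $k$-integral point of $U_1$ has level at least $\frac12,\frac12,1,1,1$. By Lemma \ref{tate}, $U_1$ carries at most $\frac{15}2\Psi+13+\frac52e(U_1)$ divisors. For $U_2$ only $k=3$ occurs, which gives at most $\frac32\Psi+1+\frac12e(U_2)$. The sum is at most $15\Psi+85$.
\end{proof}

\section{Intersection inequalities}\label{intersection}

From now on the local invariants carry the subscript $s$. We call $s$ \emph{special} if $m_s\geqslant2$; in Section \ref{two} we will add finitely many other points. Put
$$
d=2-\sum c_s,\qquad L=\sum L_s,\qquad \Psi=\sum\Psi_s,\qquad\Lambda=\sum\Lambda_s,
$$
where the sums run over the special points.

For each non-special $s$, fix an integral point with $\varphi\leqslant1$, equal to $D(0,0)$ for almost all $s$. Let $C\to\PP^1$ be a finite cover over which the $p_i$ are rational. For each $s'\in C$ over a special $s$, choose a point $P_{s'}\in I_s$. We enlarge $C$ whenever necessary, so that the chosen points become integral. Together they are the fibres of a ruled surface $\mathcal R\to C$. Degrees and intersection numbers are divided by $\deg(C/\PP^1)$, and sums over $s'$ are weighted accordingly, so that the points over each $s$ have total weight one.

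By the definition of $\varphi$, the coefficients $f$ and $g$ are regular sections of $4M$ and $6M$, where $M=-K_{\mathcal R/C}+\mathfrak d$ and $\mathfrak d$ is pulled back from a divisor of degree $d$ on $C$. Let $p$ be a section of $\mathcal R$. Then $M\cdot p=p^2+d$. The leading coefficients of $f$ and $g$ along $p$ have nonnegative degree, so
\begin{equation}\label{section}
-p^2\leqslant\frac d{1-a(p)}.
\end{equation}
This is a form of the bound $n\leqslant2/\epsilon$ for $\epsilon$-lc pairs on $\F_n$ in \cite[Lemma 1.4]{AM} and \cite[Lemma 3.1]{J}. Numerically, $2p$ equals $-K_{\mathcal R/C}$ plus $p^2$ fibres. So $p^2+p'^2\geqslant0$ for distinct sections, and the divisor of $\Delta$ gives
\begin{equation}\label{discriminant}
\sum\psi(P_{s'})+\tfrac12\sum_ie_ip_i^2\leqslant12d.
\end{equation}

\begin{lem}\label{global}
(1) If $Y$ has $n_6,n_7,n_8$ fibres of types $\tIV^*,\tIII^*,\tII^*$, then $d\geqslant0$ and
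$$
\Lambda\leqslant(36+4n_6+9n_7+20n_8)d.
$$
If $Y$ has a fibre $\tI_n$, the right hand side can be decreased by $nd/2$.

(2) Suppose that $Y$ has no fibre $\tII^*$ and that $\Psi>12d$. Choose the $P_{s'}$ at maxima of $\psi$. Then $\mathcal R$ has a negative section, over which $Y$ has a fibre $\tI_n$ with $\Psi\leqslant nd$. Here $n\leqslant19$, and $n\leqslant13$ if $Y$ has a large fibre.
\end{lem}

\begin{proof}
Moving the points $P_{s'}$ towards a section is a sequence of elementary transformations centred on it. This decreases its self-intersection by the distance moved. Applying (\ref{section}) after moving to the retractions of $p_i$, we get
$$
p_i^2\geqslant\sum\dist(P_{s'},\bar p_i)-\frac d{1-a(p_i)}.
$$
With (\ref{Lambda}) and (\ref{discriminant}), this gives
$$
\Lambda\leqslant12d+d\sum_i\frac{e_i}{2(1-a(p_i))}.
$$
The summand is $e_i/2$ for $\tI_n$. It is $e_i+4$, $e_i+9$, $e_i+20$ for the three large types, and at most $e_i$ otherwise. This proves (1).

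In (2), some $p_i$ has $p_i^2=-\eta<0$ by (\ref{discriminant}). The others have self-intersection at least $\eta$, so $\Psi\leqslant12d+(e_i-12)\eta$. Thus $e_i\geqslant13$. By Lemma \ref{pencil}(2) the fibre is $\tI_n$, and $\eta\leqslant d$ by (\ref{section}). The bounds on $n$ follow from the Shioda--Tate formula.
\end{proof}

To estimate $T$, we take as parameters the special points $s$ and the coefficients of the centres of certain discs $P$ over them. A derivation killing these numbers acts coefficientwise on expansions around the centre. Hence
\begin{equation}\label{derivation}
\nu_P(\partial f)\geqslant\nu_Pf,\qquad\nu_P(\partial g)\geqslant\nu_Pg,\qquad\nu_P(\partial\Delta)\geqslant\nu_P\Delta.
\end{equation}
We write $\delta^+=\max\{\delta,0\}$.

\begin{lem}\label{bundle}
Let $T$ be a $\C$-vector space of rational sections of a vector bundle on $\PP^1$. Suppose that after pulling back to $C$ they are regular sections of a bundle with the same generic fibre, which has a filtration with line bundle quotients of degrees at most $\delta_j$. Then
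$$
\dim T\leqslant\dim_K(K\cdot T)+\sum\delta_j^+.
$$
If all $\delta_j<1$, the last sum can be omitted.
\end{lem}

\begin{proof}
The sheaf on $\PP^1$ generated by $T$ is $\bigoplus\mathcal O(n_i)$ with $n_i\geqslant0$, and $\dim T\leqslant\sum(n_i+1)$. The induced filtration on its pull-back shows that $\sum n_i\leqslant\sum\delta_j^+$. Each $n_i$ is at most $\max\delta_j$ for the same reason.
\end{proof}

\section{Bounding the height I: two fibres of type $\tII^*$}\label{two}

Suppose that $Y$ has two fibres $\tII^*$. They are defined over $K(\sqrt\delta)$, where $\delta$ is a squarefree polynomial, possibly constant. We add the branch points of this extension to the special points. Placing the two fibres at $0$ and $\infty$ gives the familiar Inose form
$$
f=\alpha z^4,\qquad g=g_7z^7+\beta z^6+g_5z^5.
$$
The coefficients $\alpha$, $\beta$ and $\gamma=g_5g_7\neq0$ are invariant under the remaining changes of $z$, so they lie in $K$.

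The segment $I_s$ lies on the line joining $0$ and $\infty$. Computing $\varphi$ on this line gives
$$
c_s=\min\{\tfrac14\nu\alpha,\tfrac16\nu\beta,\tfrac1{12}\nu\gamma\},\qquad
I_s=\{D(0,u)\mid6c_s-\nu g_7\leqslant u\leqslant\nu g_5-6c_s\}.
$$
So $\alpha,\beta,\gamma$ are sections of $\mathcal O(8),\mathcal O(12),\mathcal O(24)$, and $\nu\gamma=12c_s+L_s$. In particular $L\leqslant12d$. Since $c_s\in\frac1{12}\Z$, no point is exceptional. At a branch point $\Gamma$ reverses the line, which therefore contains no integral point, so $c_s\geqslant\frac1{12}$. If $\ell_s=\frac16$, $L_s>0$ and $I_s$ is not folded, then its ends are integral.

The field $\C(X)$ is determined by $(\alpha,\beta,\gamma,\delta)$. Indeed the $z$-line over $K$ is the conic $v^2-\delta w^2=4\gamma$ with $v=g_7z+g_5/z$, and $f,g$ are the sections $\alpha(z\partial_z)^4$ and $(\beta+v)(z\partial_z)^6$. So the proof of (\ref{moduli}) applies to these data, with $G=\mathrm{PGL}_2\times\mathbb G_m$. We take the special points as parameters, and $T=\{(\partial\alpha,\partial\beta,\partial\gamma)\}$. The three components lie in line bundles of degrees at most $4d$, $6d$ and $12d-L$. The scaling of $z$ has been eliminated, so $T$ spans a $K$-space of dimension at most $21-\rho$. By (\ref{picard}) and Lemma \ref{bundle},
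\begin{equation}\label{inose}
h(X)\leqslant18+\sum m_s+22d-L.
\end{equation}

We claim that $m_s\leqslant235c_s+18L_s$ for every special $s$, unless $s$ is cuspidal with $\ell_s=\frac16$. For compact points this follows from Proposition \ref{typeI}, or from $c_s\geqslant\frac1{12}$ if $m_s=1$. At a cuspidal point, Lemma \ref{large} gives
$$
\Lambda_s=6L_s,\qquad\Psi_s\leqslant L_s/2,\qquad A_s\leqslant L_s^2/4.
$$
Moreover $L_s\leqslant12d\leqslant12(1+\ell_s)$. By Proposition \ref{cusp}, $m_s$ is at most $13L_s$, $32+17L_s$ and $99+18L_s$ for $\ell_s=1$, $\frac12$ and $\frac14$ respectively. The other rows are immediate.

If no cuspidal point has $\ell_s=\frac16$, then (\ref{inose}) gives
$$
h(X)\leqslant18+235(2-d)+22d+17\cdot12d\leqslant488.
$$
At a cuspidal point with $\ell_s=\frac16$ we have $m_s\leqslant53+30L_s$. If there is a special point of this kind, then $d\leqslant\frac76$, and
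$$
h(X)\leqslant18+53+235(\tfrac76-d)+22d+29\cdot12d\leqslant502+\tfrac23.
$$
Since $h(X)$ is an integer, Theorem \ref{main} holds in this case.

\section{Bounding the height II: one fibre of type $\tII^*$}\label{one}

Suppose that $Y$ has exactly one fibre $\tII^*$. It is defined over $K$, and we place it at $z=\infty$. There is at most one other large fibre, so Lemma \ref{global} gives
\begin{equation}\label{65}
6L\leqslant\Lambda\leqslant65d.
\end{equation}

On the path from $I_s$ to $\infty$ the mass is $\frac56$, and $\varphi=1-\frac16(u+\nu g_7)$, where $g_7$ is the leading coefficient of $g$. The point of this path with $\varphi=1$ is integral. These points, for all $s$, define a ruled surface on which $g_7$ has no zeros, and this surface is $\F_{12}$. We apply (\ref{moduli}) to it, with $\dim G=18$. In a local coordinate on $\F_{12}$,
$$
I_s=\{D(\zeta_s,u)\mid6c_s\leqslant u\leqslant6c_s+L_s\}.
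$$
For each special $s$ we take as parameters $s$ and the first $\lceil6c_s+L_s\rceil$ coefficients of $\zeta_s$.

Filter the pairs $(F,G)\in T$ by the degrees of $F$ and $G$ in $z$. The possible leading terms are $z^{4-j}$ in $F$, with $0\leqslant j\leqslant4$, and $z^{6-j}$ in $G$, with $-1\leqslant j\leqslant6$. Give them the weights $k=4+6j$ and $k=6+6j$. These thirteen weights add up to $248$. By (\ref{derivation}) at the two ends of $I_s$, a leading coefficient of weight $k$ is a section of $\mathcal O(2k)$ vanishing at $s$ to order at least $kc_s+j^+L_s$.

Let $q\leqslant2$ be the number of exceptional points, and put $d_1=d-q/42$. At an exceptional point the order is at least $\lceil41k/42\rceil$, which equals $k$ unless $k=42$. So the leading coefficient lies in a line bundle of degree at most $kd_1-j^+L$, increased by $q$ when $k=42$. Combining (\ref{moduli}), (\ref{picard}), the bound $23-\rho$ and Lemma \ref{bundle}, we get
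\begin{equation}\label{e8}
h(X)\leqslant18+242q+{\sum}'(m_s+1)+H,\qquad H=\sum_k(kd_1-j^+L)^++L-6d_1,
\end{equation}
where $\sum'$ runs over the special points which are not exceptional.

\begin{claim}
For these points, $m_s+1\leqslant235c_s+20L_s$.
\end{claim}

\begin{proof}
For compact points this is Proposition \ref{typeI}. At a cuspidal point, Lemma \ref{large} gives $\Psi_s\leqslant L_s$, $\Lambda_s\leqslant\frac{13}2L_s$ and $\theta\geqslant\frac{13}{24}$. So $A_s\leqslant\Lambda_s^2/78$. By (\ref{65}), $\Lambda_s\leqslant65(1+\ell_s)$. We apply Proposition \ref{cusp}.

If $\ell_s=1$, then $V_s\leqslant\frac83\Lambda_s+\Psi_s\leqslant19L_s$. If $\ell_s=\frac12$, then
$$
m_s+1-20L_s\leqslant33+\frac{\Lambda_s^2}{39}+\Lambda_s-\frac{53}3\cdot\frac2{13}\Lambda_s=33+\frac{\Lambda_s(\Lambda_s-67)}{39}<110<235c_s.
$$
If $\ell_s=\frac16$, then $m_s+1-20L_s\leqslant62+10L_s<189<235c_s$. The other rows are immediate.
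\end{proof}

The expression $H+20L$ is convex in $L$. At $L=0$ it equals $242d_1$ if $d_1\geqslant0$, and it is at most $q/7$ otherwise. At $L=65d/6$, only the weights $4$, $6$ and $12$ can contribute, so $H\leqslant16d+q/7$. Therefore
$$
H+20L\leqslant\max\{242d_1,\ 235d+q/7\}.
$$
Also $\sum'c_s=2-q-d_1$. So (\ref{e8}) and the claim give
$$
h(X)\leqslant\max\Big\{502,\ 18+242q+235\Big(2-\frac{41q}{42}\Big)+\frac q7\Big\},
$$
which is $502$ for $q\leqslant1$.

Let $q=2$, so that $d\leqslant\frac1{21}$. Any other special point has $c_s\leqslant\frac1{21}$. By Propositions \ref{typeI} and \ref{cusp}, it is cuspidal with $\ell_s=1$. But $\Psi_s\leqslant L_s<1$ by (\ref{65}), which forces $m_s=1$. So there is no other special point, $H=0$, and (\ref{e8}) gives $h(X)\leqslant502$.

\section{Bounding the height III: no fibre of type $\tII^*$}\label{none}

Suppose that $Y$ has no fibre $\tII^*$. By Lemma \ref{global}, $\Lambda\leqslant54d$, $L\leqslant9d$ and $\Psi\leqslant19d$.

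\begin{lem}\label{count}
We have
\begin{equation}\label{final}
h(X)\leqslant18+\sum_{s\text{ compact}}(m_s+1)+\sum_{s\text{ cuspidal}}(m_s+2)+H,
\end{equation}
where the sums run over special points and $H$ is as follows.

(1) If $Y$ has a large fibre, then $H=188d-30L$ for $L\leqslant4d$, and $H=71d$ for $L>4d$.

(2) If it has none, then $H=132d-\frac{13}2\Psi$ for $\Psi\leqslant12d$, and $H=36d$ for $\Psi>12d$.
\end{lem}

\begin{proof}
We apply (\ref{moduli}) to a Hirzebruch surface, so $\dim G\geqslant7$. Its non-special fibres are the points fixed in Section \ref{intersection}. Its special fibres are chosen as follows. For a single $\Gamma$-fixed point, we take an integral point at distance less than $1$; the centre then has at most one coefficient. For a whole segment $I_s$, we take an integral point at distance less than $1$ outside one end, or at distance $\frac12$ from the midpoint if $I_s$ is folded. The centres of the discs of $I_s$ are then given by at most $L_s+2$ coefficients. The parameters are the special points and these coefficients. By (\ref{picard}) and (\ref{rank}), the constant term in the resulting bound is $1+\rho+(24-\rho)-7=18$.

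We also need a section $p$ of $\mathcal R$, and we put $\eta=-p^2$. If $\mathcal R$ has a negative section, we take that one. Otherwise $-K_{\mathcal R/C}$ becomes ample after adding an arbitrarily small multiple of a fibre \cite[V.2.20, V.2.21]{H}. A general curve in a multiple of this class avoids any given finite set, and after base change it gives a section with $\eta$ arbitrarily close to $0$. Our bounds are continuous in $\eta$, so in this case we put $\eta=0$.

Consider the bundle on $C$ of pairs $(F,G)$ of sections of $4M$ and $6M$ along the fibres of $\mathcal R$. Filtering by the orders of vanishing along $p$ gives quotients of degrees
\begin{equation}\label{degrees}
4d+j\eta\quad(|j|\leqslant4),\qquad6d+j\eta\quad(|j|\leqslant6).
\end{equation}

(2) We use one $\Gamma$-fixed point $P_s\in I_s$ at which $\psi$ is maximal. Then $0\leqslant\eta\leqslant2d$ by (\ref{section}). By (\ref{derivation}), the elements of $T$ also satisfy
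$$
\nu_{P_s}(12f^2F+54gG)\geqslant12\lambda(P_s)+\Psi_s.
$$
On the subbundle $F=0$, this lowers the last thirteen degrees in (\ref{degrees}) by $\Psi$. The sum of the positive parts is even and convex in $\eta$, so it is at most
$$
42d+\sum_{i=1}^9(2id-\Psi)^+.
$$
This is convex in $\Psi$, with values $132d$ and $54d$ at $\Psi=0$ and $\Psi=12d$. If $\Psi>12d$, then $\eta\leqslant d$ by Lemma \ref{global}(2), and the sum is $36d$.

(1) We use the whole segments, and choose each $P_{s'}$ at an end. Let $Q_{s'}$ be the other end. If $\mathcal R$ has no negative section, we choose $p$ to avoid the directions along the segments. If it has one, we move each $P_{s'}$ to the retraction of $p$. When $a(p)>0$ this retraction is an end, and we redefine $Q_{s'}$ as the opposite end. In all cases $P_{s'}$ lies between $Q_{s'}$ and $p$. Put $L'=\sum\dist(P_{s'},Q_{s'})$. By (\ref{section}), either
$$
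0\leqslant\eta\leqslant4d,\ \ L'=L,\qquad\text{or}\qquad0\leqslant\eta\leqslant d,\ \ L'\geqslant L-\eta.
$$
The conditions (\ref{derivation}) at the $Q_{s'}$ lower the degrees in (\ref{degrees}) by $j^+L'$. Put
$$
S(u)=\sum_{j=0}^4(4d-ju)^++\sum_{j=0}^6(6d-ju)^+.
$$
Including the extra $L$ parameters, we have to bound $S(\eta)+S(L'-\eta)-10d+L$. The function $S$ is convex and nonincreasing. So it is enough to consider the following extreme values, given in units of $d$.
$$
\begin{array}{c|ccc}
&L=0&L=4&L=9\\\hline
\eta=0,\ L'=L&114&68&71\\
\eta=4,\ L'=L&188&68&22\\
\eta=1,\ L'=L-1&145&43&40
\end{array}
$$
Convexity in $L$ gives the result.
\end{proof}

Let $q$ be the number of exceptional points. Suppose first that $q=2$. Then $d\leqslant\frac1{21}$, so $L,\Psi<1$. As in Section \ref{one}, there is no other special point. A negative section of $\mathcal R$ would be unique, hence defined over $K$. By Proposition \ref{typeI}(2), its self-intersection would lie in $\Z\pm\frac17\pm\frac17$. This contradicts $0<\eta\leqslant4d<\frac27$. So $\eta=0$, and all degrees in (\ref{degrees}) are less than $1$. By the last assertion of Lemma \ref{bundle}, (\ref{final}) holds with $H=0$. Hence $h(X)\leqslant18+2\cdot242=502$.

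Now let $q\leqslant1$. Let $\ell_0$ be the minimum of $\ell_s$ over the special cuspidal points, with $\ell_0=1$ if there are none. Let $V$ be the sum of the $V_s$ of Proposition \ref{cusp} over these points.

\begin{lem}\label{rate}
We have $H+V\leqslant Rd$, where $R$ is as follows.

(1) $R=235$ if $\ell_0>\frac12$, and $R=298$ if $\ell_0=\frac12$.

(2) Suppose that $\ell_0<\frac12$ and all other special cuspidal points have $\ell_s>\frac12$. Then $R=323$ if $\ell_0\in\{\frac13,\frac14\}$, and $R=341$ if $\ell_0=\frac16$.

(3) In the remaining case $R=416$.
\end{lem}

\begin{proof}
We may assume that there is a special cuspidal point. We first collect the constraints given by Lemmas \ref{large} and \ref{global}. If $Y$ has no large fibre, then $\theta=\frac1{12}$, and
\begin{equation}\label{regions}
\Psi\leqslant12d,\ \ \Lambda\leqslant36d,\qquad\text{or}\qquad12d<\Psi\leqslant19d,\ \ \Lambda\leqslant36d-\Psi/2.
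\end{equation}
If $Y$ has a large fibre, then
\begin{equation}\label{ramp}
\Psi\leqslant13d,\qquad\Psi_s\leqslant3L_s,\qquad\Lambda_s\leqslant\tfrac{15}2L_s,\qquad\theta\geqslant\tfrac5{24},\qquad A_s\leqslant\Psi_sL_s.
\end{equation}

(1) Put $(k,j)=(2,1)$ if $\ell_0>\frac12$. Put $(k,j)=(3,\frac73)$ if $\ell_0=\frac12$, in which case $d\leqslant\frac32$. The area (\ref{area}) is the product of the nonnegative additive quantities $\Psi_s$ and $\Lambda_s/6-\theta\Psi_s$. So, measuring $V,H,L,\Psi,\Lambda$ in units of $d$ for this part of the proof,
\begin{equation}\label{quadratic}
V\leqslant k(\Psi\Lambda/6-\theta\Psi^2)+\Lambda+j\Psi.
\end{equation}

Suppose that there is no large fibre. For $\Psi\leqslant12$ we put $\Lambda=36$. The resulting bound for $H+V$ increases with $\Psi$, and at $\Psi=12$ it is $222$ or $298$ in the two cases. For $\Psi>12$, the bracket in (\ref{quadratic}) is at most $\Psi(36-\Psi)/6\leqslant54$. Then $H+V$ is at most $190$ or $269$.

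Suppose that there is a large fibre. If $L\leqslant4$, then $\Lambda\leqslant30$, and the bracket is at most $\Lambda^2/30\leqslant\Lambda$. So $V\leqslant37L$ and $H+V\leqslant216$. If $L>4$, then $H=71$, and maximizing (\ref{quadratic}) over $\Psi\leqslant13$ gives the following upper bounds for $V$.
$$
\begin{array}{c|cc|cc}
\text{large fibres}&\Lambda\leqslant&\theta\geqslant&k=2&k=3\\\hline
\tIV^*&40&5/24&164&225\\
\tIII^*,\text{ or two }\tIV^*&45&7/24&155&222\\
\tIII^*\text{ and another}&54&10/24&163&227
\end{array}
$$

(2) Here $d\leqslant\frac43$. Let $s_0$ be the point with $\ell_{s_0}=\ell_0$. All other points have $V_s\leqslant A_s+\Lambda_s+\Psi_s$.

If there is a large fibre, this is at most $28L_s$ by (\ref{ramp}). Also $\Psi_{s_0}=0$. So $V\leqslant28L$, or $V\leqslant30L$ if $\ell_0=\frac16$. Since $L\leqslant9d$, we get $323d$ and $341d$.

Suppose that there is no large fibre. If $\Psi_{s_0}=0$, then $V_{s_0}\leqslant5\Lambda_{s_0}$. Since $A_s\leqslant\frac{19}6d\Lambda_s\leqslant4.3\Lambda_s$, we get
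$$
H+V\leqslant5.3\Lambda+(\Psi+H)\leqslant5.3\cdot36d+132d<323d.
$$
If $L_{s_0}=0$, we use $A_s\leqslant6d\Psi_s\leqslant8\Psi_s$ instead. Then $V\leqslant\Lambda+13\Psi$, or $V\leqslant\Lambda+14\Psi$ if $\ell_0=\frac16$. By (\ref{regions}), $H+V$ is at most $310d$ or $329d$.

(3) Here $d\leqslant\frac56$. If there is a large fibre, then (\ref{ramp}) gives $V\leqslant37L$, so $H+V\leqslant404d$. If there is none, then $2A_s\leqslant10\Psi_s$, so $V\leqslant5\Lambda+13\Psi$. By (\ref{regions}), $H+V\leqslant416d$.
\end{proof}

We can now finish the proof. Put
$$
\varepsilon=(R-235)d-\sum_{s\text{ cuspidal}}(235c_s-\kappa_s).
$$
Every term of the sum is nonnegative. By (\ref{final}), Propositions \ref{typeI} and \ref{cusp}, and Lemma \ref{rate},
$$
h(X)\leqslant18+242q+235\Big(2-\frac{41q}{42}\Big)+\varepsilon.
$$
If $\ell_0>\frac12$, then $\varepsilon\leqslant0$. In case (3) of Lemma \ref{rate}, $\varepsilon\leqslant181\cdot\frac56-105-83<0$. In the other cases we have the following bounds.
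$$
\begin{array}{c|cccc}
\ell_0&1/2&1/3&1/4&1/6\\\hline
\varepsilon\leqslant&63d-\frac{167}2&88d-\frac{323}3&88d-\frac{421}4&106d-\frac{653}6\\[2pt]
\text{value at }d=1+\ell_0&11&\frac{29}3&\frac{19}4&\frac{89}6
\end{array}
$$
If $q=0$, then $d\leqslant1+\ell_0$. So $\varepsilon<15$ and $h(X)<488+15=503$. If $q=1$, then $d\leqslant\ell_0+\frac1{42}$. So $\varepsilon\leqslant0$ and $h(X)<501$.

Together with Sections \ref{two} and \ref{one}, this proves Theorem \ref{main}. \qed

\section{Examples}\label{examples}

The following known threefolds show that Theorem \ref{main} is optimal. Their bases and Hodge numbers are listed in \cite[Section 3]{T}.

\begin{example}
A crepant resolution of the general Weierstrass model over $\F_{12}$ has Hodge numbers $(11,491)$. Here $Y$ has one fibre $\tII^*$, $\rho=10$, and there are no special points. So $d=2$, and (\ref{e8}) is an equality.
\end{example}

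\begin{example}
There are blow-ups of $\F_{12}$, of Picard numbers $98$ and $194$, over which the general elliptic Calabi--Yau threefolds have Hodge numbers $(251,251)$ and $(491,11)$. The second base, which appears in \cite{AsM}, has a ruling for which $Y$ has two fibres $\tII^*$ and $\rho=18$. It has one special point, with $\ell=\frac16$, $L=14$ and
$$
m=473=53+30\cdot14.
$$
So the last bound of Proposition \ref{cusp} and the final estimate of Section \ref{two} are attained as well.
\end{example}

Our proof uses the Weierstrass equation throughout, and it does not cover fibrations without a rational section.

\begin{q}
Does $h^{1,1}+h^{2,1}\leqslant502$ hold for all Calabi--Yau threefolds fibred in curves of genus one, or in arbitrary K3 surfaces?
\end{q}

\end{document}
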